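# The real Adams conjecture in motivic homotopy theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a real $J$-homomorphism on the Grothendieck–Witt group of a scheme on which $2$ is invertible, and prove the Adams conjecture for it over every field of characteristic not two. We also prove the motivic Adams conjecture for vector bundles without inverting the characteristic. As an application, we compute the $2$-primary image of $J$ in the motivic stable stem $\pi_{8m-1,4m}$, and show that it is a direct summand.

## Introduction

One of the first uses of the Adams operations was to decide when two vector bundles have equivalent sphere bundles. The Adams conjecture [Ad63], proved by Quillen [Qu] and Sullivan [Su], gives the basic sufficient condition: if $x$ is a virtual real bundle on a finite complex, the spherical fibrations of $x$ and $\psi^kx$ are stably equivalent once $k$ is inverted. Its best known consequence is the computation of the image of $J$ in the stable homotopy groups of spheres.

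Over a scheme $X$, the role of real $K$-theory is played by the Grothendieck–Witt ring $\mathrm{GW}(X)$. Its Adams operations are due to Zibrowius [Zi] and, in general and in stable form, to Fasel and Haution [FH]. The analogue of the *complex* Adams conjecture was proved by Ananyevskiy, Elmanto, Röndigs and Yakerson [AERY]. They show that if $X$ is regular over a field of exponential characteristic $p$ and $v\in K_0(X)$, then the Thom spectrum of $k^N(\psi^kv-v)$ is trivial in $\mathrm{SH}(X)[1/p]$ for some $N$. Their paper raises two problems, which we solve here:

1. define a real $J$-homomorphism on $\mathrm{GW}(X)$, and prove the Adams conjecture for it;
2. remove the inversion of $p$, which they could avoid only when $k$ is a power of $p$.

The natural sphere bundle of a quadratic space $(V,q)$ is the affine quadric $\{q=1\}$, whose unreduced suspension we denote by $S^V$. Such objects were studied by Hu [Hu] and Bachmann [Ba17]. They do not give a homomorphism: over $\mathbb C$ we have $S^{\langle1\rangle}=S^{1,0}$, but $S^{\langle1,1\rangle}=S^{2,1}$. We therefore keep the whole function $q$, as one does when forming a Gauss sum. This leads to the category $\mathrm{SH}_{\exp}(X)$ of exponential motivic spectra (see [KS, FJ, GP]), and to a homomorphism
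$$J\colon \mathrm{GW}(X)\to \mathrm{Pic}(\mathrm{SH}_{\exp}(X)).$$
It sends hyperbolic spaces to Thom spectra, and $J(V)$ determines $S^V$ (Theorem 3.2.2).

Our main result (Theorem 5.1.1) states that for any scheme $X$ over a field of characteristic not two, any $x\in\mathrm{GW}(X)$ and any odd $k$,
$$J(\psi^kx)[1/k]\simeq J(x)[1/k].$$
In particular, quadratic spaces whose classes differ by $\psi^kx-x$ have stably equivalent affine quadrics after inverting $k$. When $X$ has no formally real residue field, we deduce that $k^N(\psi^kx-x)$ lies in the kernel of $J$ for some $N$. In contrast with topology, this last form of the conjecture is false over $\mathbb R$ (Proposition 5.3.1). Problem (2) is settled in Theorem 5.2.1. We do not treat schemes of mixed characteristic.

As in [AERY], we follow Becker–Gottlieb [BG] and Brown, and use a transfer to reduce the structure group to the normalizer of a maximal torus. Two new difficulties appear. First, the $k$-th power map does not preserve quadratic forms, and we replace it with a correspondence (§3.3). Second, the variety of maximal tori was not known to be dualizable in characteristic $p$. We prove that a cover of degree prime to $p$ is dualizable (§4.2). The stable operations of [FH] enter through their compatibility with transfers.

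The last section contains an application. For every field $F$ of characteristic not two, the $2$-primary image of $J$ in $\pi_{8m-1,4m}(\mathbb 1_F)$ is a direct summand isomorphic to
$$\mathrm{GW}(F)_{(2)}/\big(9^m(1+4h)^m-1\big),$$
where $h$ is the class of the hyperbolic plane.

## 1. Grothendieck–Witt groups and motivic spectra

Schemes are noetherian, separated, of finite Krull dimension, and have an ample family of line bundles. We use the six operations on $\mathrm{SH}$ [Ay07, CD]. We write $\mathbb 1$ for the unit, $\pi^0(X)$ for $\mathrm{End}(\mathbb 1_X)$, and $\mathrm{Th}(v)\in\mathrm{SH}(X)$ for the Thom spectrum of $v\in K_0(X)$. An object is *trivial* if it is isomorphic to the unit. The word *locally* refers to the Zariski topology.

Assume that $2$ is invertible on $X$. A *quadratic space* $(V,q)$ is a vector bundle with a nondegenerate symmetric bilinear form $b$, and $q(v)=b(v,v)$. We write $H(E)$ for the hyperbolic space of $E$, and $h=[H(\mathcal O)]$. We use two results of Fasel and Haution.

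- The ring $\mathrm{GW}(X)$ is a $\lambda$-ring [FH, Corollary 4.2.3].
- For odd $k$, there is a morphism of ring spectra $\Psi^k\colon\mathbf{GW}\to\mathbf{GW}[1/k]$ over $\mathbb Z[\frac12]$, which induces $\psi^k$ on $\mathrm{GW}(X)[1/k]$ for smooth $X$ [FH, Lemma 5.5.7, Theorem 5.5.8].

If $D$ has rank one and $k$ is odd, then $\psi^k[D]=[D]^k=[D]$. Such classes generate the Grothendieck–Witt group of a local ring, so $\psi^kx-x$ vanishes locally for every $x$.

For a field $F$ we have $\pi^0(\operatorname{Spec}F)=\mathrm{GW}(F)$ [Mo]. Thus an element of $\pi^0(X)[1/k]$ has a *rank* at each point, and a *signature* at each ordering of a residue field. The rank is locally constant, as one sees by mapping to $K$-theory. If $X$ is smooth over $\mathbb Q$, mapping to $\mathbf{GW}$ shows that the signature is locally constant on the real spectrum. All its values are then attained on $X(\mathbb R)$, by the Artin–Lang theorem. If $\xi$ is locally trivial, a morphism $\mathbb 1\to\xi[1/k]$ has ranks and signatures that are well defined up to sign.

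**Lemma 1.1.** *(i) An element of $\pi^0(X)[1/k]$ whose ranks and signatures vanish is nilpotent.*

*(ii) If $\xi$ is locally trivial, a morphism $\mathbb 1[1/k]\to\xi[1/k]$ whose ranks and signatures are units of $\mathbb Z[1/k]$ is an isomorphism.*

*Proof.* Every prime ideal of $\mathrm{GW}(F)$ contains the kernel of the rank or of a signature (see [La, VIII.7]), so both statements hold over a field. The pullbacks to the points of $X$ are jointly conservative [BH, Proposition B.3]. This proves (ii). In (i) it shows that inverting the given element kills $\mathbb 1[1/k]$, and we conclude by compactness of $\mathbb 1$. ∎

For $X$ of finite type over $K=\mathbb R$ or $\mathbb C$, we use the Betti realization from $\mathrm{SH}(X)$ to sheaves on $X(K)$. It commutes with $\otimes$, $f^*$ and $f_!$ [Ay10, Ba18]. It sends an element of $\mathrm{GW}(K)$ to its signature if $K=\mathbb R$, and to its rank if $K=\mathbb C$.

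Finally, let $G\subset\mathrm{GL}_r$ be an extension of a finite constant group by a split reductive group, over a prime field or over $\mathbb Z[\frac12]$. A vector bundle on an affine scheme is a summand of a free one. Hence every $G$-torsor over an affine scheme is pulled back from the smooth connected affine scheme
$$\mathrm{GL}_M/(G\times \mathrm{GL}_{M-r})\tag{1.a}$$
for some $M$.

## 2. Quadratic spaces of rank two

In this section $X$ is a $\mathbb Z[\frac12]$-scheme and $k\ge1$ is odd.

Let $(W,q)$ be a quadratic space of rank two. Its even Clifford algebra $C$ is quadratic étale, and $W$ is an invertible $C$-module. There is a unique $C$-valued hermitian form $\beta$ on $W$ with $\beta(z,z)=q(z)$, and $b=\frac12\mathrm{Tr}\circ\beta$. For $j\in\mathbb Z$, let $W_j$ be the $j$-th tensor power of this hermitian line, viewed as a quadratic space of rank two. The conjugate line is $W_{-1}$, so that $[W_{-j}]=[W_j]$.

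**Lemma 2.1.** *We have $\psi^k[W]=[W_k]$ in $\mathrm{GW}(X)$. If $X$ is semilocal, then $W_k\simeq W$.*

*Proof.* Define polynomials by $D_0=2$, $D_1=x$ and $D_{j+1}=xD_j-D_{j-1}$. The space $\lambda^2W$ is the trace zero part of $C$ with its norm form, and multiplication gives an isometry $\lambda^2W\otimes W\simeq W$. By Newton's formula, $\psi^k[W]$ is a polynomial in $[W]$ and $[\lambda^2W]$, which is divisible by $[W]$ since $k$ is odd. Hence $\psi^k[W]=D_k([W])$.

Write $\mathrm{Re}=\frac12\mathrm{Tr}$. We have $W_i\otimes_{\mathcal O}W_j\simeq W_{i+j}\oplus W_{i-j}$, and
$$\mathrm{Re}(c)\,\mathrm{Re}(c')=\tfrac12\big(\mathrm{Re}(cc')+\mathrm{Re}(c\bar c')\big).$$
So the classes $w_j=\langle2\rangle[W_j]$ satisfy $w_iw_j=w_{i+j}+w_{i-j}$. The differences $e_j=w_j-D_j(w_1)$ then satisfy $e_{j+1}=w_1e_j-e_{j-1}$, with $e_1=0$ and $w_1e_0=0$. Therefore $e_j=0$ for odd $j$. As $D_k$ is an odd polynomial, we get $[W_k]=D_k([W])$.

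If $X$ is semilocal, then $W$ is $C$ with a unit multiple $a$ of the norm form, and $W_k$ is $C$ with the multiple $a^k$. These are isometric. ∎

A *system of planes* over $X$ is a finite étale morphism $\pi\colon X'\to X$ with a quadratic space $W$ of rank two over $X'$. Systems of degree $m$ correspond to torsors under $\mathrm O_2\wr\mathfrak S_m$. To such a system we attach the quadratic spaces $V=\pi_*W$ and $V_k=\pi_*W_k$, equipped with the trace forms.

**Proposition 2.2.** *The spaces $V$ and $V_k$ are locally isometric. If $X$ is affine, the class $\psi^k[V]-[V_k]$ is killed by a power of $k$.*

*Proof.* The first statement follows from Lemma 2.1. For the second, by (1.a) we may assume that $X$ is smooth over $\mathbb Z[\frac12]$. The transfer $\pi_*\colon\mathrm{GW}(X')\to\mathrm{GW}(X)$ is induced by the stable transfer $\Sigma^\infty X_+\to\Sigma^\infty X'_+$. Indeed, the motivic pushforwards in Hermitian $K$-theory agree with those given by coherent duality [LR, §8], [BW, §8]. Thus $\pi_*$ commutes with the morphism of spectra $\Psi^k$. In $\mathrm{GW}(X)[1/k]$ we obtain $\psi^k[V]=\pi_*\psi^k[W]=[V_k]$. ∎

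## 3. The $J$-homomorphism

### 3.1. Exponential motivic spectra

We recall the construction of [KS, FJ, GP], which we need only at the level of homotopy categories. Let $a\colon\mathbb A^1_X\to X$ be the projection, $i$ the zero section and $j$ its open complement. The convolution
$$M*M'=\mathrm{add}_!(M\boxtimes_XM')$$
is a symmetric monoidal structure on $\mathrm{SH}(\mathbb A^1_X)$ with unit $i_*\mathbb 1$. It commutes with base change, and $a_!$ is monoidal. Call an object *constant* if it lies in the image of $a^*$. Constant objects form an ideal, since $M*a^*E\simeq a^*(a_!M\otimes E)$.

Let $\mathrm{SH}_{\exp}(X)$ be the kernel of $a_!$. There are no nonzero maps from its objects to constant ones, because $a^!=\Sigma^{2,1}a^*$. Set
$$\mathbb E=\mathrm{fib}(i_*\mathbb 1\to a^!\mathbb 1)\simeq\Sigma^{1,1}j_*\mathbb 1,\qquad \Pi(M)=M*\mathbb E.$$
We have $a_!\mathbb E=0$, so $\Pi(M)$ lies in $\mathrm{SH}_{\exp}(X)$, and the cone of $\Pi(M)\to M$ is constant. Thus $\Pi(M)$ is the fibre of $M\to a^!a_!M$. The functor $\Pi$ kills constant objects, and $\mathrm{SH}_{\exp}(X)$ is symmetric monoidal with unit $\mathbb E$.

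We have a monoidal functor $\iota=\Pi\circ i_*\colon\mathrm{SH}(X)\to\mathrm{SH}_{\exp}(X)$. In the other direction, let $\Phi$ be $\Sigma^{-1,-1}$ composed with restriction to the section $1$. Then $\Phi\circ\iota\simeq\mathrm{id}$. In particular $\iota$ is injective on Picard groups.

Since $j_*$ is fully faithful, $\mathrm{End}(\mathbb E)=\pi^0(X\times\mathbb G_m)$. More generally, suppose that $\xi\in\mathrm{SH}_{\exp}(X)$ is trivial locally on $X$. Then $\xi\simeq j_*j^*\xi$, the object $\xi^\circ=\Sigma^{-1,-1}j^*\xi$ of $\mathrm{SH}(X\times\mathbb G_m)$ is locally trivial, and
$$\mathrm{Hom}(\mathbb E,\xi)=\mathrm{Hom}(\mathbb 1,\xi^\circ).\tag{3.1.a}$$
Isomorphisms correspond to isomorphisms, also after inverting $k$. We use (3.1.a) to speak of the ranks and signatures of a morphism $\mathbb E\to\xi$.

### 3.2. Gauss sums

Assume that $2$ is invertible on $X$. For a morphism of finite type $f\colon Z\to\mathbb A^1_X$, set $\Gamma(Z,f)=\Pi(f_!\mathbb 1)$. The Künneth formula gives
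$$\Gamma(Z\times_XZ',f+f')\simeq\Gamma(Z,f)*\Gamma(Z',f').$$

**Lemma 3.2.1.** *If $L$ is a Lagrangian of the quadratic space $(V,q)$, then $\Gamma(V,q)\simeq\iota\,\mathrm{Th}(L)^{-1}$.*

*Proof.* We have $\Gamma(L,0)=\iota\,\mathrm{Th}(L)^{-1}$, so by localization it suffices to prove that $\Gamma(V\smallsetminus L,q)=0$. Let $B=(V/L)\smallsetminus0$. For $l\in L$ we have $q(v+l)=q(v)+2b(v,l)$. Hence the morphism $V\smallsetminus L\to B\times\mathbb A^1$ given by the projection and $q$ is a torsor under a vector bundle coming from $B$, namely the kernel of the tautological surjection $L_B\to\mathcal O_B$. The $!$-pushforward of $\mathbb 1$ to $B\times\mathbb A^1$ is therefore constant, and so is its pushforward to $\mathbb A^1_X$. ∎

Let $Q_V\subset V$ be the smooth $X$-scheme $\{q=1\}$, and let $S^V\in\mathrm{SH}(X)$ be the cofibre of $\Sigma^\infty(Q_V)_+\to\mathbb 1$.

**Theorem 3.2.2.** *The formula $J(V)=\Gamma(V,q)*\iota\,\mathrm{Th}(V)$ defines a group homomorphism*
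$$J\colon\mathrm{GW}(X)\to\mathrm{Pic}(\mathrm{SH}_{\exp}(X)),$$
*compatible with base change. We have*
$$J(V)^{-1}\simeq\Gamma(V,-q),\qquad J(H(E))\simeq\iota\,\mathrm{Th}(E),\qquad \Phi J(V)\simeq S^V.$$

*Proof.* Orthogonal sums are sent to convolution products. The diagonal is a Lagrangian of $(V,q)\perp(V,-q)$, so Lemma 3.2.1 gives the first formula, and $J(V)$ is invertible. If $V$ has a Lagrangian $L$, the same lemma gives $J(V)\simeq\iota\,\mathrm{Th}(L^\vee)$. Hence $J$ factors through $\mathrm{GW}(X)$, and the second formula holds.

By purity $J(V)=\Pi(q_!q^!a^!\mathbb 1)$. By homotopy invariance, this is the fibre of the counit $q_!q^!a^!\mathbb 1\to a^!\mathbb 1$. Over $\mathbb G_m$ the morphism $q$ is smooth, and the counit is $\Sigma^{2,1}$ applied to $q_\sharp\mathbb 1\to\mathbb 1$. Restricting to the section $1$ gives the third formula. ∎

### 3.3. Power maps

Let $k=2l+1$, and let $(\pi,W)$ be a system of planes over $X$. View $V$ and $V_k$ as $X$-schemes, with quadratic forms $q$ and $q_k$. The quadratic form $q_W$ of $W$ takes values in $\pi_*\mathcal O$. Consider the morphisms
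$$V_k\xleftarrow{\ \varphi\ }V\xrightarrow{\ \mu\ }V,\qquad\varphi(z)=z^{\otimes k},\quad\mu(z)=q_W(z)^l\,z.$$
We have $q_k\circ\varphi=f=q\circ\mu$, where $f(z)=\mathrm{Tr}(q_W(z)^k)$.

The morphism $\varphi$ is finite: étale locally, it raises each coordinate to the $k$-th power. So we have a unit map $\mathbb 1\to\varphi_!\mathbb 1$. Since $V$ is smooth over $X$, with tangent bundle coming from $X$, we have $\mu^!\mathbb 1\simeq\mathbb 1$, whence a trace map $\mu_!\mathbb 1\to\mathbb 1$. Together they yield
$$c\colon\Gamma(V_k,-q_k)\to\Gamma(V,-f)\to\Gamma(V,-q).\tag{3.3.a}$$
This construction commutes with base change, and takes disjoint unions of systems of planes to convolution products. Convolving with $J(V_k)$, we obtain a morphism
$$u\colon\mathbb E\to J([V_k]-[V]).$$
Its target is locally trivial by Proposition 2.2.

**Proposition 3.3.1.** *The ranks of $u$ are units of $\mathbb Z[1/k]$. So are its signatures, when $X=\operatorname{Spec}\mathbb R$ and the cover $\pi$ is split.*

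*Proof.* At a geometric point, the system of planes is a base change of the split system over $\mathbb Z[\frac12]$. The rank is constant on $\mathbb G_{m,\mathbb Z[1/2]}$, so it may be computed over $\mathbb C$. Realization respects convolution. It is therefore enough to prove that, for a single plane $W$ over $K=\mathbb R$ or $\mathbb C$, the realization of $c$ with coefficients in $\mathbb Z[1/k]$ is an isomorphism.

The cone of this realization is killed by $a_!$, so it vanishes if it is supported at the origin. Consider then the stalk at $-t$, for $t\in K^\times$. The computation made in the proof of Theorem 3.2.2 identifies (3.3.a), up to a shift, with
$$H_*(W_k,\{q_k=t\})\xrightarrow{\ \varphi^!\ }H_*(W,\{f=t\})\xrightarrow{\ \mu_*\ }H_*(W,\{q=t\}).$$
Here $\varphi^!$ is the umkehr map of the proper map $\varphi$ between oriented real vector spaces. We have $\varphi_*\varphi^!=\deg\varphi$, and this degree is $\pm1$, $\pm k$ or $k^2$.

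The map $\varphi_t(z)=t^{-l}z^{\otimes k}$ sends $\{q=t\}$ to $\{q_k=t\}$. The maps $\varphi_t\circ\mu$ and $\varphi$ agree on $\{f=t\}$, so they are linearly homotopic as maps of pairs. Hence
$$(\varphi_t)_*\,\mu_*\,\varphi^!=\deg\varphi.$$
A quadric $\{q=t\}$ is empty or homotopy equivalent to a sphere. So the source and the target of $\mu_*\varphi^!$ are free of rank one, and $\mu_*\varphi^!$ is invertible over $\mathbb Z[1/k]$. ∎

## 4. Varieties of maximal tori

In this section $F$ is a prime field of exponential characteristic $p$. The group $G$ is either $\mathrm{GL}_m$, or the split group $\mathrm{SO}_{2m+1}$ with $p\ne2$. Let $T=\mathbb G_m^m$ be its diagonal torus. The normalizer $N$ of $T$ is $\mathbb G_m\wr\mathfrak S_m$ in the first case and $\mathrm O_2\wr\mathfrak S_m$ in the second. If $p>1$, we choose a Sylow $p$-subgroup of $\mathfrak S_m$, and let $N_p$ be its semidirect product with $T$. The index of $N_p$ in $N$ is prime to $p$.

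We fix a $G$-torsor $\mathcal E$ over an $F$-scheme $X$.

### 4.1. Dualizability away from the characteristic

**Proposition 4.1.1.** *The object $\Sigma^\infty(\mathcal E/N)_+$ is dualizable in $\mathrm{SH}(X)[1/p]$.*

*Proof.* Choose an embedding $G\subset\mathrm{GL}_r$. The question is local on $X$, and $\mathcal E$ is locally pulled back from the torsor $\mathrm{GL}_r\to B=\mathrm{GL}_r/G$. So we may assume that $\mathcal E$ is this torsor. Let $M\in\mathrm{SH}(B)[1/p]$ be our object, and let $C$ be the cone of $M^\vee\otimes M\to\underline{\mathrm{Hom}}(M,M)$. We must prove that $C=0$.

Over any field, smooth varieties are dualizable after inverting $p$ [EK, Theorem 3.2.1]. By continuity $M$ is dualizable over a dense open $U\subset B$, so that $C|_U=0$. The formation of $C$ commutes with smooth base change. Hence its pullbacks along the action and the projection $\mathrm{GL}_r\times B\to B$ are isomorphic.

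Let $b\colon\operatorname{Spec}\kappa\to B$ be a point. It follows that $b^*C$ vanishes on the nonempty open subscheme $\{g: gb\in U\}$ of $\mathrm{GL}_{r,\kappa}$. If $\kappa$ is infinite, this open has a rational point, and $b^*C=0$. If $\kappa$ is finite, it has points over two extensions of coprime degrees. By transfer, $b^*C$ is then killed by two elements of $\mathrm{GW}(\kappa)$ of coprime ranks. These generate the unit ideal, so again $b^*C=0$. ∎

### 4.2. Dualizability at the characteristic

Assume that $p>1$. The argument rests on the fact that finite $p$-groups embed in unitriangular groups. This is also the reason why their étale classifying spaces are contractible in characteristic $p$ [MV, §4.3].

Call a smooth $F$-variety $Y$ *good* if the pushforward $y_\sharp\mathrm{Th}(v)$ along $y\colon Y\to\operatorname{Spec}F$ is dualizable for every $v\in K_0(Y)$. Purity and homotopy invariance give the following rules.

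- A smooth variety stratified by good smooth subvarieties is good.
- If $Y'\to Y$ is a locally trivial bundle of affine spaces, then $Y'$ is good if and only if $Y$ is.
- If $Y$ is good, then so is $Y\times\mathbb G_m$, since $K_0(Y\times\mathbb G_m)=K_0(Y)$.

By a *unitriangular group* we mean a product of groups of unipotent upper triangular matrices over $F$.

**Lemma 4.2.1.** *Let $P$ be a finite $p$-group acting on a finite set $\Lambda$, and let $H=\mathbb G_m^\Lambda\rtimes P$. Let $R$ be a representation of $P$ over $F$, and view $V=\mathbb A^\Lambda\oplus R$ as a representation of $H$, of dimension $n$. Let $P\subset U(F)$ be an embedding into a unitriangular group. Then the variety*
$$Y=(\mathrm{Isom}(V,\mathbb A^n)\times U)/H$$
*is good.*

*Proof.* We use induction on $n$. If $n=0$, then $Y=U/P$. Choose a central series $(U_i)$ of $U$ with quotients $\mathbb G_a$. Each map $U/PU_{i+1}\to U/PU_i$ is a torsor under a quotient of $\mathbb G_a$ by a finite subgroup, and such a quotient is isomorphic to $\mathbb G_a$. Hence $Y$ is good.

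Let $n>0$. The image of $P$ in $\mathrm{GL}(R)$ lies in a unitriangular subgroup $U'$. Replacing $U$ with $U\times U'$ replaces $Y$ with a $U'$-torsor over it, which is a bundle of affine spaces. After this replacement, the substitution
$$(g,u,u')\mapsto\big(g\circ(1\oplus u'^{-1}),u,u'\big)$$
identifies $Y$ with the variety attached to the trivial action of $P$ on $R$. We may thus assume that this action is trivial.

Suppose that $R\neq0$, and pick a nonzero vector $e\in R$. The map $g\mapsto g(e)$ induces a $\mathrm{GL}_n$-equivariant morphism $Y\to\mathbb A^n\smallsetminus0$. Stratify the target by the position of the last nonzero coordinate. The strata have the form $\mathbb G_m\times\mathbb A^d$, and the morphism is trivial over each of them. Its fibre is a vector bundle torsor over $(\mathrm{Isom}(V/e,\mathbb A^{n-1})\times U)/H$, which is good by induction.

Suppose that $R=0$. The last coordinate of $g$ is a nonzero linear form on $\mathbb A^\Lambda$. The $H$-orbits of such forms are represented by the forms $\lambda_I=\sum_{i\in I}x_i$, for nonempty $I\subset\Lambda$. The stabilizer of $\lambda_I$ is $H_I=\mathbb G_m^{\Lambda\smallsetminus I}\rtimes P_I$, where $P_I$ is the stabilizer of $I$. The orbits induce a stratification of $Y$ by smooth subvarieties. Restriction of $g$ to $\ker\lambda_I$ exhibits the stratum of $\lambda_I$ as a vector bundle torsor over
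$$(\mathrm{Isom}(\ker\lambda_I,\mathbb A^{n-1})\times U)/H_I.$$
Now $\ker\lambda_I$ is the sum of $\mathbb A^{\Lambda\smallsetminus I}$ and a representation of $P_I$. So this variety is good by induction. ∎

**Proposition 4.2.2.** *The object $\Sigma^\infty(\mathcal E/N_p)_+$ is dualizable in $\mathrm{SH}(X)$.*

*Proof.* Lemma 4.2.1 with $R=0$ shows that a $U$-torsor over $\mathrm{GL}_m/N_p$ is good. Hence $\mathrm{GL}_m/N_p$ is good. This settles the case $G=\mathrm{GL}_m$, as $\mathcal E$ is then locally trivial.

If $G=\mathrm{SO}_{2m+1}$, let $G'$ be the stabilizer of a maximal isotropic subspace, with Levi subgroup $\mathrm{GL}_m\supset N_p$. Torsors under $G'$ are locally trivial. So $\mathcal E/N_p\to\mathcal E/G'$ is a locally trivial bundle, whose fibre is the product of $\mathrm{GL}_m/N_p$ with an affine space. It therefore defines a dualizable object over $\mathcal E/G'$. Finally, $\sharp$-pushforward along the smooth projective morphism $\mathcal E/G'\to X$ preserves dualizable objects. ∎

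### 4.3. Descent of trivializations

A point of $\mathcal E/N$ over $x\in X$ is a maximal torus of the twisted form of $G$ at $x$. We call a real point of $\mathcal E/N$ *compact* if this torus is compact. The Euler characteristics in the next proof are those of [An] and [AERY].

**Proposition 4.3.1.** *Assume that $X$ is smooth and connected, and that $G=\mathrm{SO}_{2m+1}$ if $p=1$. Let $f\colon\mathcal E/N\to X$ be the projection, and let $\xi\in\mathrm{SH}(X)$ be locally trivial. Suppose given $u\colon\mathbb 1\to f^*\xi[1/k]$ whose ranks, and whose signatures at the compact real points, are units of $\mathbb Z[1/k]$. Then $\xi[1/k]$ is trivial.*

*Proof.* Let $H$ be $N$ or $N_p$, let $Y=\mathcal E/H$, and let $M=\Sigma^\infty Y_+$. When $H=N$, we also invert $p$. Then $M$ is dualizable, so it has a Becker–Gottlieb transfer $\mathbb 1\to M$. By adjunction $u$ gives a map $M\to\xi[1/k]$. Let $u_H$ be the composite of these two maps.

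At a point $x$, trivialize $\xi$. Then $u_H$ becomes the trace of multiplication by $u\in\pi^0(Y_x)[1/k]$ on $\Sigma^\infty(Y_x)_+$. We compute its rank using $\ell$-adic cohomology over an algebraic closure. The variety $G/H$ is connected, so $u$ acts as the scalar $\operatorname{rank}u$. The cohomology of $G/T$ lies in even degrees and is the regular representation of $N/T$. That of $G/H$ is the subspace of $H/T$-invariants. Hence
$$\operatorname{rank}u_H=[N:H]\cdot\operatorname{rank}u.$$

Suppose that $p>1$. After multiplying $u_N$ by a power of $p$, we have two morphisms $\mathbb 1\to\xi[1/k]$. Up to units of $\mathbb Z[1/k]$, their ranks are a power of $p$ and an integer prime to $p$. Some $\mathbb Z[1/k]$-linear combination has rank $1$ at a chosen point, hence rank $\pm1$ everywhere. It is a trivialization by Lemma 1.1.

Suppose that $p=1$, and let $x\in X(\mathbb R)$. The signature of $u_N$ at $x$ is
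$$\sum_C\chi(C)\cdot\operatorname{sign}(u|_C),$$
where $C$ runs over the connected components of $Y_x(\mathbb R)$. A real quadratic space of rank $2m+1$ is the sum of $m$ definite planes and a line, so its special orthogonal group has a compact maximal torus $S$. A maximal torus normalized by $S$ is centralized by $S$, hence equal to it. Thus $S(\mathbb R)$ has exactly one fixed point on $Y_x(\mathbb R)$. The Euler characteristic of $C$ is that of its fixed locus, so the sum reduces to the signature of $u$ at this compact point. By Lemma 1.1, $u_N$ is a trivialization. ∎

## 5. The Adams conjecture

### 5.1. The real case

**Theorem 5.1.1.** *Let $X$ be a scheme over a field of characteristic not two. Let $x\in\mathrm{GW}(X)$, and let $k\geq1$ be odd. Then*
$$J(\psi^kx)[1/k]\simeq J(x)[1/k]\quad\text{in }\mathrm{SH}_{\exp}(X).$$
*If no residue field of $X$ is formally real, then $J(k^N(\psi^kx-x))$ is trivial for some $N\in\mathbb N$.*

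*Proof.* The object $\xi=J(\psi^kx-x)$ is locally trivial. By Lemma A.2, it suffices to prove that $\xi[1/k]$ is trivial.

Pullback along a vector bundle torsor is fully faithful. Using a Jouanolou–Thomason device, we may therefore assume that $X$ is affine, and also connected. The classes $x$ for which the statement holds form a subgroup, which contains the spaces of rank one. Adding one or two of those to a given quadratic space, we reduce to the case where $x$ is the class of the space attached to an $\mathrm{SO}_{2m+1}$-torsor $\mathcal E$. By (1.a), we may assume that $X$ is smooth over the prime field.

The scheme $Y=\mathcal E/N$ is affine. Over $Y$ we have $x=[V]+[D]$, where $V$ comes from a system of planes and $D$ has rank one. Thus
$$\xi|_Y\simeq J([V_k]-[V])*J(\psi^k[V]-[V_k]).$$
By Proposition 2.2, the second factor is locally trivial and its order divides a power of $k$. By Lemma A.1, it becomes trivial after inverting $k$. The morphism of §3.3 then gives a morphism $u\colon\mathbb E\to\xi[1/k]|_Y$.

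At a compact real point of $Y$, the system of planes consists of $m$ real planes. So by Proposition 3.3.1, the ranks of $u$ and its signatures above such points are units. Now apply Proposition 4.3.1 to $\xi^\circ$ over $X\times\mathbb G_m$. It shows that $\xi^\circ[1/k]$ is trivial, and we conclude by (3.1.a). ∎

Applying $\Phi$ gives a statement in the usual motivic category.

**Corollary 5.1.2.** *Let $X$, $x$ and $k$ be as above. If $V,V'$ are quadratic spaces with $[V']-[V]=\psi^kx-x$, then $S^{V}[1/k]\simeq S^{V'}[1/k]$ in $\mathrm{SH}(X)$.*

**Remark 5.1.3.** The integer $k$ must be odd. For even $k$ we have $\psi^k\langle-1\rangle=\langle1\rangle$. Over $\mathbb R$, the real realizations of $S^{\langle-1\rangle}$ and $S^{\langle1\rangle}$ are spheres of different dimensions.

### 5.2. The complex case

The next statement is proved in [AERY] in characteristic zero, and in characteristic $p$ after inverting $p$.

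**Theorem 5.2.1.** *Let $X$ be a scheme over a field of characteristic $p>0$. For every $v\in K_0(X)$ and every $k\ge1$, there is $N\in\mathbb N$ such that $\mathrm{Th}(k^N(\psi^kv-v))$ is trivial in $\mathrm{SH}(X)$.*

*Proof.* As above, we may assume that $X$ is smooth, connected and affine over $\mathbb F_p$, and that $v$ is the class of the bundle attached to a $\mathrm{GL}_m$-torsor $\mathcal E$. Over $Y=\mathcal E/N$ we have $v=[\pi_*L]$, where $\pi$ is finite étale and $L$ is a line bundle.

The stable Adams operations on $K$-theory [Ri, Definition 5.3.2] commute with $\pi_*$. So the class $\psi^kv-[\pi_*L^{\otimes k}]$ is killed by a power $d$ of $k$. The map $z\mapsto z^{\otimes k}$ induces a morphism $\mathrm{Th}(\pi_*L)\to\mathrm{Th}(\pi_*L^{\otimes k})$ of rank $\pm k^m$. Its $d$-th power gives a morphism $\mathbb 1\to\xi|_Y$, where $\xi=\mathrm{Th}(d(\psi^kv-v))$. By Proposition 4.3.1, the object $\xi[1/k]$ is trivial, and Lemma A.2 concludes the proof. ∎

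### 5.3. A counterexample over the real numbers

The hypothesis in the second part of Theorem 5.1.1 cannot be dropped.

**Proposition 5.3.1.** *There are a smooth real variety $X$ and a quadratic space $W$ of rank two over $X$ such that $J(d(\psi^3[W]-[W]))$ is nontrivial for every odd $d$.*

*Proof.* Equip $\mathbb C^4$ with the hermitian form of matrix $I=\mathrm{diag}(1,-1,-1,-1)$. Let $X\subset\mathrm{Res}_{\mathbb C/\mathbb R}\mathbb P^3$ be the open subvariety of non-isotropic lines, and let $W$ be the tautological hermitian line. We claim that the signatures $s_+,s_-$ of any $\alpha\in\pi^0(X)$, at the positive and at the negative lines, are congruent modulo $8$.

Let $C_2$ act on $\mathbb{CP}^3$ through $I$. The map $\ell\mapsto(\ell,I\ell)$ from $\mathbb{CP}^3$ to $X(\mathbb C)$ is equivariant. The fixed locus of $\mathbb{CP}^3$ consists of one positive line and a plane $\mathbb{CP}^2$ of negative lines. By equivariant realization [HO], $\alpha$ gives a stable cohomotopy class on $\mathbb{CP}^3$, hence an element of
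$$K_{C_2}(\mathbb{CP}^3)=\mathbb Z[\sigma,L]/\big(\sigma^2-1,(L-1)(L-\sigma)^3\big).$$
Setting $\sigma=-1$ gives a polynomial $g(L)$. Its restrictions to the two fixed components come from the stable cohomotopy of those components, so they are the constants $s_+$ and $s_-$. Thus $g(1)=s_+$ and $g\equiv s_-\bmod(L+1)^3$. This proves the claim.

Let $d>0$ be odd, and let $V=W^{\perp d}$, so that $\psi^3[V]=[V_3]$. Suppose that $J(V_3)\simeq J(V)$. Then (3.3.a) yields an endomorphism of $\Phi\Gamma(V,-q)$. This object is dualizable, because an affine quadric is the complement of a smooth divisor in a smooth projective one. Let $\alpha\in\pi^0(X)$ be the trace of the endomorphism.

We compute the signatures of $\alpha$ as in Proposition 3.3.1. At a real point, $\mu$ is a homeomorphism and $\varphi$ has degree $\pm3^d$. At a positive line the level sets of $-q$, $-f$ and $-q_3$ at $1$ are empty, so $\varphi_*$ is invertible and $s_+=\pm3^d$. At a negative line they are spheres, so $\varphi_*=\pm3^d$ and $s_-=\pm1$. Since $3^d\equiv3\bmod8$, this contradicts the claim. ∎

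## 6. The image of $J$

Let $m\ge1$ and $n=4m$. We work over a base $S$ which is either $\operatorname{Spec}\mathbb Z[\frac12]$ or the spectrum of a field $F$ of characteristic not two.

Let $Q$ be the quadric $\sum_{i=1}^nx_iy_i=z(1+z)$. Let $U,U'$ be the complements of the two components of $\{x_1=\dots=x_n=0\}$. Both are $\mathbb A^1$-contractible [ADF, Theorem 3.1.1], and $U\cap U'$ is a bundle of affine spaces over $\mathbb A^n\smallsetminus0$. Hence $U\cap U'\simeq S^{2n-1,n}$ and $Q\simeq S^{2n,n}$. We use the base point $o$ where $x_n=1$ and the other coordinates vanish.

Since $S^{2n,n}\simeq(\mathrm{H}\mathbb P^1)^{\wedge2m}$, the reduced group $\widetilde{\mathrm{GW}}(Q)$ is a free $\mathrm{GW}(S)$-module of rank one. In the notation of [FH], a generator is $g=\gamma^{-m}\prod_{i=1}^{2m}(u_i-\tau)$. By [FH, 5.3.1 and 5.3.4], after inverting $3$ we have
$$\psi^3g=\theta^mg,\qquad\text{where }\theta=9(h+\langle-1\rangle)^2=9(1+4h).\tag{6.a}$$

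A class $\alpha\in\widetilde{\mathrm{GW}}(Q)$ vanishes on $U$ and on $U'$. Choose trivializations of $J(\alpha)$ over these two opens. Their ratio is a unit of $\pi^0((U\cap U')\times\mathbb G_m)$. Restrict it to $1\in\mathbb G_m$, and divide it by its value at $o$. The result does not depend on the choices, because $U$ and $U'$ are contractible. We write it as $1+J_m(\alpha)$, where
$$J_m(\alpha)\in\tilde\pi^0(U\cap U')=\pi_{2n-1,n}(\mathbb 1_S).$$
This ideal has square zero, as $U\cap U'$ is a suspension. So $J_m$ is a group homomorphism, and it commutes with base change. By Theorem 3.2.2, $J_m$ is given by the clutching map of the affine quadric bundle, as the classical $J$-homomorphism is given by that of the sphere bundle.

**Lemma 6.1.** *Over $F$, the map $J_m$ is $\mathrm{GW}(F)$-linear, and $(\theta^m-1)J_m(g)$ is killed by a power of $3$.*

*Proof.* For $c\in F^\times$, the automorphism $(x_1,y_1)\mapsto(cx_1,c^{-1}y_1)$ preserves $U$, $U'$ and $o$. It acts as $\langle c\rangle$ on the source and on the target of $J_m$, which proves linearity. By Theorem 5.1.1, the object $J(\psi^3g-g)[1/3]$ is trivial on $Q$. Hence $J_m(\psi^3g-g)$ vanishes after inverting $3$, and we conclude by (6.a). ∎

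**Theorem 6.2.** *For every field $F$ of characteristic not two, the map $J_m$ induces a split injection of $\mathrm{GW}(F)$-modules*
$$\mathrm{GW}(F)_{(2)}/(\theta^m-1)\to\pi_{8m-1,4m}(\mathbb 1_F)_{(2)}.$$

*Proof.* The map is well defined by Lemma 6.1. Let $\mathbf L$ be the fibre of $\Psi^3-1$ on $\mathbf{GW}_{(2)}$, and lift the unit to a map $\mathbb 1\to\mathbf L$ over $\mathbb Z[\frac12]$. We have $\pi_{2n,n}\mathbf{GW}=\mathrm{GW}(S)\cdot g$, and $\pi_{2n-1,n}\mathbf{GW}=\mathrm W^1(S)=0$ (see [Sc]). So $\pi_{2n-1,n}\mathbf L$ is a quotient of $\mathrm{GW}(S)_{(2)}$. Over $F$, by (6.a), we obtain a $\mathrm{GW}(F)$-linear map
$$e\colon\pi_{2n-1,n}(\mathbb 1_F)_{(2)}\to\pi_{2n-1,n}\mathbf L=\mathrm{GW}(F)_{(2)}/(\theta^m-1).$$
It suffices to show that $e(J_m(g))$ is a unit. The ring $\mathrm{GW}(F)_{(2)}$ is local, so we must show that this element has odd rank. It comes from $\mathbb Z[\frac12]$, and we may therefore take $F=\mathbb C$. Then $\theta=81$.

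By Lemma 6.1 the element $J_m(g)$ is torsion, so it lifts to $\pi_{2n,n}(\mathbb 1\otimes\mathbb Q/\mathbb Z)$. Let $\delta$ be the image of a lift in $\pi_{2n,n}(\mathbf{GW}\otimes\mathbb Q/\mathbb Z)=\mathbb Q/\mathbb Z$. Comparing boundary maps gives $e(J_m(g))=\pm(81^m-1)\delta$, at the prime $2$.

The forgetful map and complex realization send $g$ to a generator of $\widetilde K(S^{8m})$. This has two consequences. First, the real bundle defined by $g$ generates $\widetilde{KO}(S^{8m})$, so $J_m(g)$ realizes to a generator of the classical image of $J$. Second, $\delta$ is, up to sign, the complex $e$-invariant of this realization. By Adams [Ad66, §7], the $2$-primary part of the order of that invariant is $2^{v_2(m)+4}$. This is also the $2$-primary part of $81^m-1$. Hence $e(J_m(g))$ is odd. ∎

**Remark 6.3.** For $m=1$ and $F=\mathbb R$, we have $\theta-1=8+36h$. The summand is then $\mathbb Z/32\oplus\mathbb Z/4$, and the $2$-primary order of $J_1(g)$ is $32$, whereas it is $16$ over $\mathbb C$. This should be compared with the order of the Hopf map $\sigma$ found by Dugger and Isaksen [DI]. A connective version of $\mathbf L$ is studied in [BIK] as a model for the image of $J$.

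## Appendix A. Locally trivial invertible objects

Let $\xi$ be a locally trivial object of $\mathrm{SH}(X)$ or of $\mathrm{SH}_{\exp}(X)$, and write $\xi^d$ for its tensor powers. Over an open $U$, the endomorphism ring of the unit is $\pi^0(U)$ or $\pi^0(U\times\mathbb G_m)$, so Lemma 1.1 applies to it. By Mayer–Vietoris, two trivializations over $U$ and $U'$ that agree on $U\cap U'$ extend to a trivialization over $U\cup U'$.

**Lemma A.1.** *If $\xi^d$ is trivial for an odd integer $d$ dividing a power of $k$, then $\xi[1/k]$ is trivial.*

*Proof.* Fix a trivialization $\theta$ of $\xi^d$. Call a trivialization $\tau$ of $\xi[1/k]$ over an open *normalized* if $\tau^d=\theta$. In a $\mathbb Z[1/k]$-algebra, the group of units of the form $1+\nu$ with $\nu$ nilpotent is uniquely $d$-divisible. So by Lemma 1.1, a trivialization $\tau$ can be rescaled to a normalized one whenever $\theta/\tau^d$ has ranks and signatures equal to $1$.

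Let $\tau$ be a local trivialization of $\xi$ itself. The unit $c=\theta/\tau^d$ has ranks and signatures $\pm1$, and $\theta/(c\tau)^d=c^{1-d}$. As $d$ is odd, $c\tau$ can be normalized. So normalized trivializations exist locally.

Two normalized trivializations over the same open differ by a unit $c$ with $c^d=1$. Its ranks and signatures are $1$, so $c-1$ is nilpotent, and hence $c=1$. Normalized trivializations over two opens therefore extend to a trivialization over the union, which can again be normalized. We conclude by induction on a finite cover. ∎

The next lemma is a variant of the mod $k$ Dold theorem of [AERY].

**Lemma A.2.** *Assume that no residue field of $X$ is formally real. If $\xi[1/k]$ is trivial, then $\xi^{k^N}$ is trivial for some $N$.*

*Proof.* We may assume that $X$ is connected. Choose a morphism $u$ from the unit to $\xi$ which becomes invertible after inverting $k$. Its rank is $\pm d$, where $d>0$ divides a power of $k$. Below, $M$ and $M'$ denote powers of $k$. Call an open $U$ *adapted* if, for some $M$, there is a trivialization $\tau$ of $\xi^M$ over $U$ with $u^M=d^M\tau$.

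It is enough that $u^M/\tau$ have rank $d^M$. Indeed, by Lemma 1.1 we then have $u^M=(d^M+\nu)\tau$ with $\nu^r=0$ for some $r$. For large $M'$, the coefficient $\binom{M'}{i}$ is divisible by $d^{Mi}$ for $0<i<r$. So $(d^M+\nu)^{M'}$ is $d^{MM'}$ times a unit, and $U$ is adapted. In particular, every connected open over which $\xi$ is trivial is adapted.

Let $U,U'$ be adapted, with trivializations $\tau,\tau'$ for a common $M$. On $U\cap U'$ we have $\tau'/\tau=1+\nu$ with $d^M\nu=0$. Then $\nu$ has rank zero, so it is nilpotent, and $(1+\nu)^{M'}=1$ for large $M'$. Thus $\tau^{M'}$ and $\tau'^{M'}$ extend to a trivialization $\tau''$ over $U\cup U'$. The ratio $u^{MM'}/\tau''$ has rank $d^{MM'}$, so $U\cup U'$ is adapted. By induction, $X$ is adapted. ∎
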